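# Intersections of random walk ranges: annealed and quenched rates, and the Swiss cheese limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact logarithmic upper tail of the number of sites visited by all of $p$ independent simple random walks on $\mathbb Z^d$, in every case where this number is finite. We do the same for the time one walk spends on the common range of the others. We also find the quenched rates, when some of the walks are frozen; they are strictly larger than the annealed ones. Finally, we show that walks conditioned on a large intersection have the local statistics of independent random interlacements, with an intensity profile that is unique up to translation.

## 1. Introduction

Let $S^1,\dots,S^p$ be independent simple random walks on $\mathbb Z^d$ started at $0$. Write $\ell^i(x)$ for the total number of visits of $S^i$ to $x$, $\boldsymbol\ell=(\ell^1,\dots,\ell^p)$, and $\mathcal R^i$ for the range of $S^i$. We assume throughout that
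$$p(d-2)>d .$$
Thus $d\ge5$ and $p\ge2$, or $d=4$ and $p\ge3$, or $d=3$ and $p\ge4$. These are exactly the cases in which $\bigcap_i\mathcal R^i$ is almost surely finite.

Let $g$ be the Green function, $\kappa=1/g(0)$ and $\gamma=1-2/d$. We study two random variables $Z$, each with an associated function $\Theta$ on $[0,\infty)^p$:
$$\text{(R)}\qquad Z=|\mathcal R^1\cap\dots\cap\mathcal R^p|,\qquad \Theta(u)=\prod_{i\le p}(1-e^{-\kappa u_i});$$
$$\text{(L)}\qquad Z=\ell^p(\mathcal R^1\cap\dots\cap\mathcal R^{p-1}),\qquad \Theta(u)=u_p\prod_{i<p}(1-e^{-\kappa u_i}).$$

### Previous results

For two walks and $d\ge5$, Khanin, Mazel, Shlosman and Sinai [13] identified the exponent $\gamma$ in case (R). Van den Berg, Bolthausen and den Hollander [3] obtained a variational rate for Wiener sausages observed up to time $bt$, and proposed the "Swiss cheese" picture. Phetpradap [17] adapted their result to random walks.

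Asselah and Schapira [1] proved that $t^{-\gamma}\log\mathbb P(Z>t)$ converges in case (R) when $p=2$ and $d\ge5$, and that the limit equals the finite-horizon one for large $b$. In case (L) they obtained bounds with non-matching constants. They left open the limit in case (L), the quenched problem, and the link with random interlacements suggested by Sznitman.

For $p\ge3$, the best bounds I know in case (R) are those of [2, Theorem 1.8]. The lower bound is $e^{-c_1t^\gamma}$. The upper bound is $e^{-c_2t^\gamma}$ for $d\ge5$, and only $e^{-c_2(t/\log t)^\gamma}$ for $d=3,4$.

For one walk in a fixed macroscopic box, exact rates for monotone local functionals are due to Sznitman [19] and Chiarini and Nitzschner [7]. Conditional limits of occupation measures were proved by Erhard and Poisat [12] for the skeleton of a walk with small range, and by Park [16] for Brownian intersections when $p(d-2)<d$.

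### New results

Put $2^*=2d/(d-2)$, $\dot H^1=\{\phi\in L^{2^*}(\mathbb R^d):\nabla\phi\in L^2\}$ and $\mathcal E(\phi)=\frac1{2d}\int|\nabla\phi|^2$. Fix a set $Q\subset\{1,\dots,p\}$ of $q$ *frozen* walks, $1\le q<p$, and let $\mathcal F_Q$ be the $\sigma$-field they generate. For $\alpha\ge1$, let $\alpha_i=\alpha$ if $i\in Q$ and $\alpha_i=1$ otherwise. With $\boldsymbol\phi^2=(\phi_1^2,\dots,\phi_p^2)$, define
$$I(\alpha)=\inf\Big\{\sum_{i=1}^p\alpha_i\mathcal E(\phi_i):\ \phi_i\in\dot H^1,\ \int\Theta(\boldsymbol\phi^2)\ge1\Big\},\qquad I=I(1),\qquad I(\infty)=\infty .$$

**Theorem 1 (annealed rate).** In both cases (R) and (L), $0<I<\infty$ and
$$\lim_{t\to\infty}t^{-\gamma}\log\mathbb P(Z>t)=-I .$$

**Theorem 2 (quenched rate).** Let
$$\alpha_*=\frac{(p-q)(d-2)}{d-q(d-2)}\ \text{ if }q(d-2)<d,\qquad \alpha_*=\infty\ \text{ otherwise.}$$
In both cases, $I(\alpha_*)>I$ and, almost surely,
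$$\lim_{t\to\infty}t^{-\gamma}\log\mathbb P(Z>t\mid\mathcal F_Q)=-I(\alpha_*).$$

For two walks, freezing one of them therefore multiplies its energy by $(d-2)/2$.

Let $\nu_u$ be the law on $\mathbb N^{\mathbb Z^d}$ of the visit counts of random interlacements at level $u$. For a function $F(n_1,\dots,n_p)$ on $(\mathbb N^{\mathbb Z^d})^p$, put
$$\Theta_F(u_1,\dots,u_p)=\int F\,d(\nu_{u_1}\otimes\dots\otimes\nu_{u_p}).$$
We call $F$ *local* if it depends on finitely many coordinates. A *test* is a pair $(\chi,F)$, where $\chi\in C_c(\mathbb R^d)$ and $F$ is either bounded and local or one of the functions $n_i(0)$.

**Theorem 3 (Swiss cheese limit).** Consider case (R).

(a) There is a positive, radial, strictly decreasing function $\psi$ such that the nonnegative minimizers for $I$ are exactly $\phi_1=\dots=\phi_p=\psi(\cdot-y)$, $y\in\mathbb R^d$. Moreover $\psi(y)\sim c|y|^{2-d}$ at infinity, with $c>0$.

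(b) There are random sites $X_t$ such that, for every test $(\chi,F)$,
$$\frac1t\sum_x\chi\Big(\frac{x-X_t}{t^{1/d}}\Big)F(\boldsymbol\ell(x+\cdot))\longrightarrow\int\chi\,\Theta_F(\psi^2,\dots,\psi^2)\tag{1}$$
in probability under $\mathbb P(\,\cdot\mid Z>t)$.

**Corollary 4.** Consider case (R).

(a) Under $\mathbb P(\,\cdot\mid Z>t)$, the fraction of $\bigcap_i\mathcal R^i$ outside the ball $B(X_t,Lt^{1/d})$ converges in probability to $\int_{|y|>L}(1-e^{-\kappa\psi^2})^p$. This is asymptotic to $cL^{d-2p(d-2)}$ as $L\to\infty$.

(b) Let $Z_b$ be the number of sites visited by all the walks by time $bt$. Put $b_*=\int\psi^2$, which is finite if and only if $d\ge5$. If $b>b_*$, then $t^{-\gamma}\log\mathbb P(Z_b>t)\to-I$. If $b<b_*$, the upper limit is strictly less than $-I$.

For $p=2$ and $d\ge5$, case (R) of Theorem 1 and Corollary 4(b) recover the main theorem of [1]. To my knowledge the other cases of Theorem 1, and Theorems 2 and 3(b), are new. For $p=2$, Corollary 4(a) shows that all but a fraction $\varepsilon$ of the intersection lies within a radius of order $\varepsilon^{-1/(3d-8)}t^{1/d}$. The bound in [1] is stretched exponential in $1/\varepsilon$.

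The proofs do not use the finite-horizon results. Section 3 confines the intersection to boundedly many boxes of side about $t^{1/d}$. Section 4 replaces local functionals by their interlacement averages. Section 5 bounds the probability of an occupation profile in several boxes while keeping the full cost of travelling between them. This last feature lets us sum fractional moments over all positions of the boxes, which gives the quenched constant.

## 2. Preliminaries

Constants $c,C$ may depend on parameters already fixed, but never on $N$ or $t$.

A *cell* is a set $\mathsf C_z=\mathbb Z^d\cap N(z+[0,1)^d)$, $z\in\mathbb Z^d$. For an integer $m$ dividing $N$, each cell is split into $m^d$ cubic *blocks* of side $N/m$, and $\bar f(x)$ is the average of $f$ over the block containing $x$. In $\mathbb R^d$, $\Pi$ denotes averaging over the cubes $m^{-1}(z+[0,1)^d)$, and a *step function* is a function constant on these cubes. We let $N\to\infty$ along multiples of $m$. Given $t$, we take $N=m\lfloor t^{1/d}/m\rfloor$, so that $N^d\le t$ and $N^d\sim t$.

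**Occupation times.** For $V\ge0$ let $\|V\|_g=\sup_{y:V(y)>0}(g*V)(y)$. The Markov property gives Kac's bound $\mathbb E\langle V,\ell\rangle^j\le j!\,\|V\|_g^j$, from any starting point. Also $\|1_A\|_g\le C|A|^{2/d}$. Hence
$$\mathbb P(\langle V,\ell\rangle\ge s)\le2e^{-s/(2\|V\|_g)},\qquad\mathbb P(\ell(A)\ge s)\le2e^{-cs|A|^{-2/d}}.\tag2$$

**Visiting several cells.** Let $\mathcal Z_k$ be the family of nonempty subsets of $\mathbb Z^d$ with at most $k$ points. For $\mathbf z\in\mathcal Z_k$, let $\mathsf V(\mathbf z)$ be the event that the walk visits every $\mathsf C_z$, $z\in\mathbf z$. We then say that the walk *visits* $\mathbf z$. Put
$$\Gamma(\mathbf z)=\sum\prod_{j\ge1}(1+|z_j-z_{j-1}|)^{2-d},$$
where the sum is over the orderings $z_1,z_2,\dots$ of $\mathbf z$, and $z_0=0$.

A nearest-neighbour walk among conductances in $[1/R,R]$ hits $y$ from $x$ with probability at most $C_R(1+|x-y|)^{2-d}$. This follows by summing the Gaussian upper bound [8] for its lazy version. Summing over one visited point in each cell and over the order of the visits, we get for any such walk
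$$\mathbb P(\mathsf V(\mathbf z))\le C_{R,k}N^{dk}\,\Gamma(\mathbf z).\tag3$$
Summing over the increments $z_j-z_{j-1}$ gives
$$\sum_{\mathbf z\in\mathcal Z_k}\Gamma(\mathbf z)^{s}<\infty\quad\text{if }s(d-2)>d.\tag4$$

**Interlacements and isomorphisms.** We use the standard facts $\int n(0)\,d\nu_u=u$, $\nu_u(n\equiv0\text{ on }B)=e^{-u\operatorname{cap}(B)}$ and $\nu_{u+u'}=\nu_u*\nu_{u'}$. They imply that $\Theta_F$ is Lipschitz for bounded local $F$. We can write $Z=\sum_xF_Z(\boldsymbol\ell(x+\cdot))$ for the obvious local function $F_Z$, and then $\Theta_{F_Z}=\Theta$.

Let $\eta$ be the Gaussian free field with covariance $g$, independent of everything else. For finitely supported $\lambda:\mathbb Z^d\to[0,\infty)$, put $f_\lambda(n)=\prod_y(1+\lambda_y)^{-n(y)}$. This is the Laplace transform of the occupation times obtained by giving each visit an independent mean-one exponential duration.

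Sznitman's isomorphism [18] says that the interlacement occupation times at level $u$, plus $\frac12\eta^2$, have the law of $\frac12(\eta+\sqrt{2u})^2$. So there are $c_\lambda>0$ and $\beta_\lambda\ge0$ with
$$\int f_\lambda\,d\nu_u=e^{-\beta_\lambda u},\qquad\mathbb E\,e^{-\frac12\sum_y\lambda_y(\eta_y+h)^2}=c_\lambda e^{-\beta_\lambda h^2/2}\quad(h\in\mathbb R).\tag5$$

Let $\mathcal L$ be the total occupation field of a walk started at $x_0$, with the same exponential durations, and let $Y=\frac12(\eta+1)^2$. Eisenbaum's isomorphism [10] says that $\mathbb E\Phi(\mathcal L+Y)=\mathbb E[(1+\eta_{x_0})\Phi(Y)]$ for bounded measurable $\Phi$. By Cauchy–Schwarz,
$$\mathbb P(\mathcal L+Y\in\cdot\,)\le C\,\mathbb P(Y\in\cdot\,)^{1/2}.\tag6$$

**The variational problem.** Dilating space gives
$$\sum_i\alpha_i\mathcal E(\phi_i)\ge I(\alpha)\Big(\int\Theta(\boldsymbol\phi^2)\Big)^\gamma.\tag7$$
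Since $(p-1)(d-2)>2$, the Hölder and Sobolev inequalities give
$$\int\Theta(\boldsymbol\phi^2)\le\|\phi_p^2\|_{\frac d{d-2}}\prod_{i<p}\|1\wedge\phi_i^2\|_{\frac{(p-1)d}2}\le C\,\mathcal E(\phi_p)\prod_{i<p}\mathcal E(\phi_i)^{\frac2{(p-1)(d-2)}}.$$
Thus, among admissible families of bounded total energy, each $\mathcal E(\phi_i)$ is bounded away from $0$. It follows that $0<I<\infty$, that $I(\alpha)>I$ for $\alpha>1$, and that $I(\alpha)\to\infty$ as $\alpha\to\infty$. Also $I(\alpha)\le I(\alpha')\le(\alpha'/\alpha)I(\alpha)$ for $\alpha\le\alpha'$, so $I(\cdot)$ is continuous. Note that $\alpha_*>1$.

## 3. Localization

**Proposition 5.** For all $K\ge1$ and $\delta>0$ there is $k$ such that the following holds outside an event of probability $O(e^{-KN^{d-2}})$. There is a collection of at most $k$ cells $\mathsf C_z$ with $|z|\le e^{KN^{d-2}}$, each visited by all the walks, such that the sites outside these cells contribute at most $\delta N^d$ to $Z$.

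*Proof.* Call an event negligible if its probability is $O(e^{-KN^{d-2}})$. Let $\Lambda$ be the union of the cells with $|z|\le e^{KN^{d-2}}$. Since $p(d-2)\ge d+1$, the bound $\sum_{x\notin\Lambda}g(x)^p$ shows that $\{\bigcap_i\mathcal R^i\not\subset\Lambda\}$ is negligible. Put $A_j=\Lambda\cap\mathcal R^1\cap\dots\cap\mathcal R^j$, with $A_0=\Lambda$. A site $x\in\Lambda$ contributes at most $1_{A_{p-1}}(x)\ell^p(x)$ to $Z$.

*Step 1: a weighted bound.* Fix $a$ with $d/p<a<d-2$, and let $\omega_y(x)=(1+|x-y|/N)^{-a}$. For $0\le j<p$ set
$$W_j=\max_{y_1,\dots,y_{p-j}\in\Lambda}\ \sum_{x\in A_j}\omega_{y_1}(x)\cdots\omega_{y_{p-j}}(x).$$
We claim that $\{W_j>C_jN^d\}$ is negligible for suitable constants $C_j$. For $j=0$ this follows from Hölder's inequality, because $ap>d$.

For $j\ge1$, condition on the first $j-1$ walks and suppose $W_{j-1}\le C_{j-1}N^d$. Let $V=1_{A_{j-1}}\omega_{y_1}\cdots\omega_{y_{p-j}}\le1$. The inequality
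$$g(x-y)\le g(x-y)1_{|x-y|\le N}+CN^{2-d}\omega_y(x)$$
gives $\|V\|_g\le C(1+C_{j-1})N^2$. The sum in the definition of $W_j$ is at most $\langle V,\ell^j\rangle$. By (2), the conditional probability that $W_j>C_jN^d$ is at most
$$2|\Lambda|^p\exp\big(-cC_jN^{d-2}/(1+C_{j-1})\big).$$
This is negligible for large $C_j$, which proves the claim.

*Step 2: light cells.* Call a cell *heavy* if it contains more than $\rho N^d$ points of $A_{p-1}$. Let $A'$ be the part of $A_{p-1}$ outside the heavy cells. Suppose $W_{p-1}\le C_{p-1}N^d$. Splitting the sum over $x\in A'$ at $|x-y|=LN$, with $L\ge1$, we find
$$\|1_{A'}\|_g\le C(\rho L^dN^d)^{2/d}+CN^{2-d}L^{a+2-d}W_{p-1}\le C\big(\rho^{2/d}L^2+L^{a+2-d}\big)N^2 .$$
Choose $L$ large and then $\rho$ small. By (2), the event $\{\ell^p(A')>\delta N^d\}$ is negligible.

*Step 3: heavy cells.* This step follows the counting argument of [1, Section 5]. If $S^p$ visits $k$ heavy cells, then all the walks visit some $k$-point set $\mathbf z$ in whose cells $S^1$ spends time at least $k\rho N^d$. Fix $\theta\in(0,1)$ with $(p-\theta)(d-2)>d$. By (2)–(4), this has probability at most
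$$\sum_{\mathbf z}\mathbb P(\mathsf V(\mathbf z))^{p-\theta}\big(2e^{-c\rho k^\gamma N^{d-2}}\big)^\theta\le C(k)N^{dkp}e^{-c\theta\rho k^\gamma N^{d-2}}.$$
This is negligible for large $k$. The heavy cells visited by $S^p$ form the required collection. ∎

## 4. Replacement by interlacement averages

For random fields $U,U'$ on $\mathbb Z^d$, depending on $m$ and $N$, write $U\approx U'$ if for every $\delta>0$
$$\lim_{m\to\infty}\limsup_{N\to\infty}N^{2-d}\log\sup\,\mathbb P\Big(\Big|\sum_{x\in\mathsf C}w_x(U_x-U'_x)\Big|>\delta N^d\Big)=-\infty .$$
The supremum is over cells $\mathsf C$, deterministic weights $|w_x|\le1$, and starting points of the walks. This relation is transitive and compatible with linear combinations. In this section $c$ and $C$ do not depend on $m$.

**Proposition 6.** If $F$ is bounded and local, or $F=n_i(0)$, or $F=F_Z$, then
$$F(\boldsymbol\ell(x+\cdot))\approx\Theta_F(\bar{\boldsymbol\ell}(x)).$$

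A related estimate for interlacements appears in [19]. Isomorphism theorems were used for large deviations of local times by Castell [6] and by Li and Sznitman [14].

*Proof. Step 1: the free field.* Write $E_\lambda(Y)_x=\exp(-\sum_y\lambda_yY_{x+y})$. We first prove
$$Y\approx\bar Y,\qquad E_\lambda(Y)\approx c_\lambda e^{-\beta_\lambda(\bar Y-g(0)/2)}.\tag8$$
Put $h=1+\bar\eta$ and $\xi=\eta-\bar\eta$, so that $Y=\frac12(h+\xi)^2$.

For finitely supported $v$, let $f=g*(v-\bar v)$. The variance $\sigma^2$ of $\langle v,\xi\rangle$ equals both $\langle v,f-\bar f\rangle$ and the discrete Dirichlet energy of $f$. The Poincaré inequality in each block therefore gives $\sigma^2\le C(N/m)\|v\|_2\,\sigma$. So the covariance of $\xi$ has operator norm at most $C(N/m)^2$. By Gaussian concentration, a function $\Phi$ of finitely many coordinates that is $L$-Lipschitz for the $\ell^2$ norm satisfies
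$$\mathbb P(|\Phi(\xi)-\mathbb E\Phi(\xi)|>s)\le2\exp\big(-cs^2m^2/(LN)^2\big).\tag9$$

The covariance of $\eta$ on $\mathsf C$ has norm at most $CN^2$. Hence, for large $R$, we have $\|1+\eta\|_{\ell^2(\mathsf C)}\le RN^{d/2}$ except with probability $2e^{-cR^2N^{d-2}}$. Since $R$ is arbitrary, we may work on this event. There $h$ and $\xi$ obey the same norm bound.

For a *deterministic* block-constant $h$ obeying this bound, consider
$$\Phi_1=\sum_{x\in\mathsf C}w_xh_x\xi_x,\qquad\Phi_2=\sum_{x\in\mathsf C}w_x\,e^{-\frac12\sum_y\lambda_y(h_x+\xi_{x+y})^2}.$$
Both are $CN^{d/2}$-Lipschitz in $\xi$. For fixed $m$, $\sup_x\mathbb E\bar\eta_x^2\to0$. So by (5) their means are $0$ and $\sum_x w_xc_\lambda e^{-\beta_\lambda h_x^2/2}+o(N^d)$. By (9), a deviation of $\delta N^d$ from the mean has probability at most $2e^{-c\delta^2m^2N^{d-2}}$.

On our event, both functions are also $CN^{d/2}$-Lipschitz in $h$. For each $\varepsilon>0$, the admissible $h$ have an $\varepsilon N^{d/2}$-net whose size does not depend on $N$. A union bound thus allows us to insert the random $h$. Moreover, $h_{x+y}=h_x$ for all $y\in\operatorname{supp}\lambda$, except at $O(mN^{d-1})$ sites $x$. We obtain
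$$h\xi\approx0,\qquad E_\lambda(Y)\approx c_\lambda e^{-\beta_\lambda h^2/2}.$$

For $w\ge0$, the function $\Phi_3=(\sum_{\mathsf C}w_x\xi_x^2)^{1/2}$ is $1$-Lipschitz. Its variance is $O(N^2)$, and $\mathbb E\Phi_3^2=g(0)\sum_x w_x+o(N^d)$. Applying (9) to the positive and negative parts of a general $w$ gives $\xi^2\approx g(0)$. Hence $Y\approx\frac12(h^2+g(0))$.

Apply this last relation to the $2^{m^d}$ block-constant weights with values $\pm1$. It shows that $\sum_{\mathsf C}|\bar Y-\frac12(h^2+g(0))|\le\delta N^d$, up to a probability as small as in the definition of $\approx$. Both parts of (8) follow.

*Step 2: one walk.* By (6), the relations (8) also hold for $Y'=\mathcal L+Y$. By (5),
$$\mathbb E[Y'_x\mid\ell]=\ell(x)+\tfrac12(1+g(0)),\qquad\mathbb E[E_\lambda(Y')_x\mid\ell]=c_\lambda e^{-\beta_\lambda/2}f_\lambda(\ell(x+\cdot)).$$
By (2), $\ell(\mathsf C)\le N^{d+1}$ except with probability $2e^{-cN^{d-1}}$. On that event, the conditional variances of $\sum_{\mathsf C}wY'$ and $\sum_{\mathsf C}wE_\lambda(Y')$ are $o(N^{2d})$, uniformly. Indeed, given $\ell$, the $\mathcal L_x$ are independent with variances $\ell(x)$, and the covariances of the stationary fields $Y$ and $E_\lambda(Y)$ tend to $0$ at infinity.

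So, with conditional probability at least $1/2$, these two sums and the $m^d$ block sums of $Y'$ are all within $o(N^d)$ of their conditional means. In that case a violation by $\delta N^d$ of one of the relations
$$\ell\approx\bar\ell,\qquad f_\lambda(\ell(x+\cdot))\approx e^{-\beta_\lambda\bar\ell(x)}\tag{10}$$
produces a violation by $c\delta N^d$ of the corresponding relation (8) for $Y'$. This proves (10).

*Step 3: several walks.* The estimates are uniform in $w$. By conditioning, we may therefore multiply (10) by any bounded field depending only on the other walks. Replacing one factor at a time proves the proposition for $F=\prod_if_{\lambda^i}(n_i)$.

Fix a finite set $B$. By Stone–Weierstrass, the linear combinations of these products, with all $\lambda^i$ supported in $B$, are dense in $C((\mathbb N\cup\{\infty\})^{B\times\{1,\dots,p\}})$. So the proposition holds for every function in this space.

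Now let $F$ be bounded and depend only on the coordinates in $B$. Its product with the indicator that all these coordinates are at most $R$ belongs to that space. This truncation changes each of the two sums being compared by at most $CR^{-1}\sum_i\ell^i(\mathsf C^+)$, where $\mathsf C^+$ is the union of $\mathsf C$ and the cells touching it. By (2), this exceeds $\delta N^d$ with probability at most $Ce^{-c\delta RN^{d-2}}$. Letting $R\to\infty$ settles the bounded case.

It remains to treat $F_Z$ in case (L). By (10) we may replace $\ell^p$ by $\bar\ell^p$. After truncating $\bar\ell^p$ at level $R$, we may replace the other factors as before. To justify the truncation, suppose $\sum_{\mathsf C}(\bar\ell^p-R)_+>\delta N^d$. Then some union $A$ of blocks of $\mathsf C$ satisfies
$$\ell^p(A)\ge\max(R|A|,\delta N^d)\ge(R|A|)^{2/d}(\delta N^d)^\gamma .$$
By (2), this has probability at most $2^{m^d+1}\exp(-cR^{2/d}\delta^\gamma N^{d-2})$. Again let $R\to\infty$. ∎

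## 5. The cost of a profile in several boxes

Fix positive integers $k,M,m$. For one walk, put $u(y)=\bar\ell(\lfloor Ny\rfloor)$, $y\in\mathbb R^d$. For $\mathbf z\in\mathcal Z_k$, let $D_{\mathbf z}=\mathbf z+[-M,M)^d$ and
$$e(\mathbf z)=\min\big\{\mathcal E(\phi):\ \|\Pi\phi^2-u\|_{L^1(D_{\mathbf z})}\le1/m\big\}.$$
The minimum exists by Rellich's theorem.

**Proposition 7.** For every $E\ge0$, uniformly in $\mathbf z\in\mathcal Z_k$,
$$\mathbb P(\mathsf V(\mathbf z),\ e(\mathbf z)\ge E)\le\Gamma(\mathbf z)\,e^{-(E+o(1))N^{d-2}}.$$

*Proof.* For $E=0$ use (3). For $E>0$, it suffices to prove the bound along a subsequence of an arbitrary sequence $(N,\mathbf z_N)$. We may thus assume that $D_{\mathbf z_N}$ is a disjoint union of sets $y_{j,N}+D_j$, $j\le r$. Here each $D_j$ is a fixed finite union of unit cubes, $y_{j,N}\in\mathbb Z^d$, and $|y_{j,N}-y_{j',N}|\to\infty$ for $j\ne j'$. The restriction of $u$ to $D_{\mathbf z_N}$ becomes an element $U$ of the finite-dimensional cone of nonnegative step functions on $\bigsqcup_jD_j$.

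*Step 1: duality.* On this cone let
$$J(a)=\sum_j\inf\{\mathcal E(\phi):\Pi\phi^2=a_j\text{ on }D_j\}\in[0,\infty].$$
The function $J$ is positively homogeneous. It is subadditive, because $\mathcal E(\sqrt{\phi^2+\tilde\phi^2})\le\mathcal E(\phi)+\mathcal E(\tilde\phi)$. It is lower semicontinuous by Rellich's theorem, and $J(a)\ge c\int a$ by Sobolev's inequality.

Call a real step function $v=(v_j)$ on $\bigsqcup_jD_j$ *subcritical* if, for some $\theta<1$, we have $\int_{D_j}v_j\phi^2\le\theta\mathcal E(\phi)$ for all $j$ and $\phi$. A lower semicontinuous sublinear function is the supremum of the linear forms below it. Therefore
$$J(a)=\sup_{v\text{ subcritical}}\int va.\tag{11}$$

*Step 2: an exponential moment.* We claim that, for subcritical $v$ and large $N$,
$$\mathbb E\big[e^{N^{d-2}\int vU};\,\mathsf V(\mathbf z_N)\big]\le CN^{dk}\,\Gamma(\mathbf z_N).\tag{12}$$
Choose $\varepsilon>0$ so that $v'_j=(v_j+\varepsilon)1_{D_j}$ is still subcritical. By Lax–Milgram there is $H_j\in1+\dot H^1$ with $-\frac1{2d}\Delta H_j=v_j'H_j$. It is continuous by elliptic regularity. The function $H_j-1$ is the potential of $v'_jH_j$ for $-\frac1{2d}\Delta$, so it tends to $0$ at infinity. Testing the equation against the negative part of $H_j$ and using subcriticality gives $H_j\ge0$. Harnack's inequality then gives $\inf H_j>0$.

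On $\mathbb Z^d$ define
$$\rho(x)=N^{-2}\sum_j(v_j'H_j)(x/N-y_{j,N}),\qquad h=1+g*\rho .$$
Since $g$ is asymptotic to the Green function of $-\frac1{2d}\Delta$, Riemann sums give, uniformly in $x$,
$$h(x)=1+\sum_j\big(H_j(x/N-y_{j,N})-1\big)+o(1).$$
As the $y_{j,N}$ separate, $h$ is bounded above and below by positive constants. On $N(y_{j,N}+D_j)$ it equals $H_j(x/N-y_{j,N})+o(1)$.

Let $P$ be the transition operator of the walk. Then $h-Ph=\rho$, so $\log(h/Ph)\ge\rho/h$. Thus, for large $N$,
$$\sum_x\ell(x)\log\frac{h}{Ph}(x)\ge N^{d-2}\int vU .$$
Up to time $n$, the walk with conductances $h(x)h(y)$ has density
$$\frac{h(S_n)}{h(S_0)}\prod_{i<n}\frac h{Ph}(S_i)$$
with respect to simple random walk. Apply (3) to that walk, on the event that all the cells are visited by time $n$. Fatou's lemma as $n\to\infty$ gives (12).

*Step 3: covering.* Let $\mathcal K$ be the closed set of elements of the cone at $L^1$ distance at least $1/(2m)$ from the bounded set $\{J<E\}$.

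Take a finite $1/(4m)$-net of $\{J<E\}$. Each point of the net is within $1/(4m)$ of $(\Pi\phi_j^2|_{D_j})_j$, for some $\phi_j\in C_c^\infty$ with $\sum_j\mathcal E(\phi_j)<E$. For large $N$, the function $\sum_j\phi_j(\cdot-y_{j,N})$ has that same total energy and those same averages on the sets $y_{j,N}+D_j$. Hence $e(\mathbf z_N)\ge E$ implies $U\in\mathcal K$.

Let $E'<E$. By (11), the open half-spaces $\{a:\int va>E'\}$, with $v$ subcritical, cover $\mathcal K$. A small positive constant $v$ already covers all but a bounded part of $\mathcal K$, so finitely many half-spaces suffice. Apply Markov's inequality and (12) to each of them, and let $E'\uparrow E$. ∎

## 6. Upper bounds in Theorems 1 and 2

Write $u^i$ and $e^i(\mathbf z)$ for the quantities of Section 5 attached to $S^i$, and $\mathbf u=(u^1,\dots,u^p)$.

**Lemma 8.** Fix $K,M\ge1$ and $\delta\in(0,1/8)$, and take $k$ from Proposition 5. For all large $m$, there is an event $\Omega_N$ with $\mathbb P(\Omega_N^c)=O(e^{-KN^{d-2}})$ and the following property. On $\Omega_N\cap\{Z>t\}$, all the walks visit some $\mathbf z\in\mathcal Z_k$ whose points have norm at most $e^{KN^{d-2}}$. For this $\mathbf z$, either $\max_ie^i(\mathbf z)\ge K$, or there are $\phi_1,\dots,\phi_p$ with
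$$\mathcal E(\phi_i)=e^i(\mathbf z),\qquad\|\phi_i^2-u^i\|_{L^1(D_{\mathbf z})}\le\delta,\qquad\int_{\mathbf z+[0,1)^d}\Theta(\boldsymbol\phi^2)\ge1-3\delta.\tag{13}$$

*Proof.* Let $\Omega_N$ be the event that the conclusion of Proposition 5 holds and that, in every cell with $|z|\le e^{KN^{d-2}}$, the error in Proposition 6 for $F_Z$ and $w=1$ is at most $\delta N^d/k$. For large $m$, a union bound gives the required probability. On $\Omega_N\cap\{Z>t\}$, the cells of Proposition 5 give a set $\mathbf z$ with
$$\int_{\mathbf z+[0,1)^d}\Theta(\mathbf u)\ge1-2\delta .$$

Suppose all $e^i(\mathbf z)<K$, and let $\phi_i$ be the corresponding minimizers. The $L^1$ Poincaré inequality, followed by the Hölder and Sobolev inequalities, gives
$$\|\phi_i^2-\Pi\phi_i^2\|_{L^1(D_{\mathbf z})}\le Cm^{-1}\|\nabla(\phi_i^2)\|_{L^1(D_{\mathbf z})}\le Cm^{-1}|D_{\mathbf z}|^{1/d}K .$$
So $\Delta:=\sum_i\|\phi_i^2-u^i\|_{L^1(D_{\mathbf z})}\le C/m$, with $C$ independent of $m$. In both cases (R) and (L),
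$$|\Theta(\mathbf u)-\Theta(\boldsymbol\phi^2)|\le|u^p-\phi_p^2|+\phi_p^2\Big(1\wedge\sum_i|u^i-\phi_i^2|\Big).$$
By Hölder's inequality with exponents $d/(d-2)$ and $d/2$, the integral of the right side over $D_{\mathbf z}$ is at most $\Delta+CK\Delta^{2/d}$. Thus (13) holds for large $m$. ∎

**Lemma 9.** Fix $k,M,m$, and let $1\le\alpha<\alpha_*$ and $E>0$. Let $\mathsf A$ be the event that all the walks visit some $\mathbf z\in\mathcal Z_k$ with $\sum_i\alpha_ie^i(\mathbf z)\ge E$. Then
$$\mathbb E\big[\mathbb P(\mathsf A\mid\mathcal F_Q)^{1/\alpha}\big]\le e^{-(E/\alpha+o(1))N^{d-2}}.$$

*Proof.* Round each $e^i(\mathbf z)\wedge E$ down to a multiple $E_i$ of $\varepsilon$. This produces finitely many vectors $(E_i)$, each with $\sum_i\alpha_iE_i\ge E-p\alpha\varepsilon$. Let $\mathsf A_i$ be the event that $S^i$ visits $\mathbf z$ and $e^i(\mathbf z)\ge E_i$. Then
$$\mathbb P(\mathsf A\mid\mathcal F_Q)\le\sum_{(E_i)}\sum_{\mathbf z}\prod_{i\in Q}1_{\mathsf A_i}\prod_{i\notin Q}\mathbb P(\mathsf A_i).$$
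By subadditivity of $x\mapsto x^{1/\alpha}$ and Proposition 7, the expectation in the lemma is at most
$$e^{-(E/\alpha-p\varepsilon+o(1))N^{d-2}}\sum_{\mathbf z}\Gamma(\mathbf z)^{q+(p-q)/\alpha}.$$
The condition $\alpha<\alpha_*$ is exactly the condition under which (4) applies to this sum. Let $\varepsilon\to0$. ∎

Take $M=1$, $K=I(\alpha)+1$ and $E=(1-3\delta)I(\alpha)$. By Lemma 8 and (7), $\{Z>t\}\subset\Omega_N^c\cup\mathsf A$. Use Jensen's inequality for $\Omega_N^c$ and Lemma 9 for $\mathsf A$, and then let $\delta\to0$. We obtain
$$\limsup_{t\to\infty}t^{-\gamma}\log\mathbb E\big[\mathbb P(Z>t\mid\mathcal F_Q)^{1/\alpha}\big]\le-I(\alpha)/\alpha\qquad(1\le\alpha<\alpha_*).$$

For $\alpha=1$ this is the upper bound in Theorem 1. For general $\alpha$, Markov's inequality and Borel–Cantelli along integer $t$ give, almost surely,
$$\limsup_{t\to\infty} t^{-\gamma}\log\mathbb P(Z>t\mid\mathcal F_Q)\le-I(\alpha).$$
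Letting $\alpha\uparrow\alpha_*$ along a sequence gives the upper bound in Theorem 2. This also completes the proof of Theorem 2 when $\alpha_*=\infty$.

## 7. Lower bounds in Theorems 1 and 2

**Lemma 10.** Let $0\ne\phi\in C_c^\infty$, $T>\int\phi^2$, $\varepsilon\in(0,1)$ and $m\ge1$. Put $n=2\lfloor TN^d/2\rfloor$. Let $\mathsf G(\phi)$ be the event that, for every grid cube $B$ of side $1/m$, the walk spends time at least $(1-\varepsilon)N^d\int_B\phi^2$ in $NB$ during its first $n$ steps. Then
$$\mathbb P(\mathsf G(\phi))\ge e^{-(\mathcal E(\phi)+o(1))N^{d-2}}.$$

*Proof.* Let $\tau=\int\phi^2$ and $\mu=\tau^{-1}\phi^2dy$. For each of the finitely many grid cubes with $\mu(B)>0$, choose a continuous $0\le\chi_B\le1$, supported in the interior of $B$, with $\mu(\chi_B)>(1-\varepsilon/2)\mu(B)$. Choose $r>0$ smaller than all the distances from $\operatorname{supp}\chi_B$ to $\partial B$. Let $O$ be an open ball centred at $0$ containing $\operatorname{supp}\phi$.

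Let $W$ be Brownian motion with generator $\frac1{2d}\Delta$. Consider the event that $W$ stays in $O$ up to time $s$, and that $\int_0^s\chi_B(W_v)\,dv>(1-\varepsilon/2)s\mu(B)$ for all these $B$. The second condition puts the normalized occupation measure in a weak neighbourhood of $\mu$. By the Donsker–Varadhan lower bound for Brownian motion killed outside $O$ [9], this event has probability $\pi(s)\ge\exp(-s\mathcal E(\phi)/\tau-o(s))$.

The event is open in path space. Fix a large integer $s$ and apply Donsker's theorem. For large $N$, a walk started anywhere within distance $rN$ of $0$ does both of the following with probability at least $c\pi(s)$, where $c$ does not depend on $s$:

- it spends time at least $(1-\varepsilon/2)s\mu(B)N^2$ in each $NB$ during its first $sN^2$ steps;
- it is again within distance $rN$ of $0$ at time $(s+1)N^2$.

Repeat this $\lfloor\tau N^{d-2}/s\rfloor$ times. For large $s$ this takes fewer than $n$ steps and produces $\mathsf G(\phi)$. Letting $s\to\infty$ after $N\to\infty$ gives the bound. ∎

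Let $\alpha=1$ for Theorem 1, and $\alpha=\alpha_*<\infty$ for Theorem 2. By dilation, density and Fatou's lemma, we can choose $\phi_i\in C_c^\infty$ with $\int\Theta(\boldsymbol\phi^2)>1$ and with $\sum_i\alpha_i\mathcal E(\phi_i)$ arbitrarily close to $I(\alpha)$.

Fix $T>\max_i\int\phi_i^2$, an integer $M$ such that $[-M,M)^d$ contains all the supports, and $K>\sum_i\alpha_i\mathcal E(\phi_i)+1$. Choose $\varepsilon,\delta>0$ such that, for all large $m$,
$$\int\Theta\big((1-\varepsilon)\Pi\boldsymbol\phi^2\big)>1+2\delta .$$
Put $\pi_i=\mathbb P(\mathsf G(\phi_i))$. Say that $S^i$ *marks* $x$ if, for some time $j$, $S^i_j=x$ and the path $S^i_{j+\cdot}-x$ satisfies $\mathsf G(\phi_i)$.

Let $\mathsf B_N$ be the event that some $x$ with $|x|\le e^{KN^{d-2}}$ is marked by all the walks, but $x+N[-M,M)^d$ contributes at most $(1+\delta)N^d$ to $Z$. Proposition 6 is uniform in the starting points, so it applies to the grid translated by $x$. Since $\Theta$ is nondecreasing, a union bound over $x$ gives, for $m$ fixed large enough and all large $N$,
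$$\mathbb P(\mathsf B_N)\le e^{-2KN^{d-2}}.\tag{14}$$
Asking all the walks to mark $0$ at time $0$ gives $\mathbb P(Z>t)\ge\prod_i\pi_i-\mathbb P(\mathsf B_N)$. With Lemma 10, this completes the proof of Theorem 1.

For Theorem 2 we must find a site marked by the frozen walks. Put $E_Q=\sum_{i\in Q}\mathcal E(\phi_i)$ and $D=d-q(d-2)>0$.

**Lemma 11.** Let $\varepsilon'>0$. Almost surely, for all large $N$, the frozen walks all mark some site $x$ with $|x|\le\exp((E_Q/D+\varepsilon')N^{d-2})$.

*Proof.* Cut each walk into consecutive pieces of $n$ steps, numbered from $0$. Call a piece of $S^i$ *good* if its increments satisfy $\mathsf G(\phi_i)$. Pieces are good independently, with probability $\pi_i$. Let
$$J_0=\big\lceil\exp((2E_Q/D+\varepsilon')N^{d-2})\big\rceil .$$
By the law of the iterated logarithm and Borel–Cantelli, it suffices to find a common mark within the first $J_0e^{o(N^{d-2})}$ pieces, with a failure probability summable in $N$.

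If $q=1$, then $D=2$, and the failure probability $(1-\pi_i)^{J_0}$ is summable by Lemma 10.

The only other case is $d=3$, $q=2$, $D=1$. Label the frozen walks $1$ and $2$. Let $J\ge J_0$, and suppose these walks start at even sites within distance $\sqrt{Jn}$ of $0$. Let $H$ count the pairs $j,j'\in[J,2J)$ such that $S^1_{jn}=S^2_{j'n}$, piece $j$ of $S^1$ is good, and piece $j'$ of $S^2$ is good. Put $\mu=\pi_1\pi_2J^{1/2}n^{-3/2}$. By Lemma 10, $\mu\ge1$ for large $N$. The local limit theorem gives $\mathbb EH\ge c\mu$.

For the second moment, take pairs $(j,j')$ and $(l,l')$, and let $\Delta=|j-l|+|j'-l'|$. Condition on the increments of the at most four pieces concerned. Both meetings occur if and only if
$$S^1_{ln}-S^1_{jn}=S^2_{l'n}-S^2_{j'n}\qquad\text{and}\qquad S^1_{jn}=S^2_{j'n}.$$
The first equation involves at least $\Delta-2$ unconditioned pieces, and no piece of index less than $J$. So the conditional probability is at most
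$$C\big(1+n(\Delta-2)_+\big)^{-3/2}(Jn)^{-3/2}.$$

The terms with $j\ne l$ and $j'\ne l'$ carry a factor $(\pi_1\pi_2)^2$. Given $(j,j')$, there are $O(\Delta)$ of them for each $\Delta\le2J$, so they contribute at most $C(\mu+\mu^2)$. The other terms carry a factor at most $\pi_1\pi_2$. There are $O(1)$ of them for each $\Delta$, so they contribute at most $C\mu$. Hence $\mathbb P(H>0)\ge c_0>0$.

Now run successive trials $r=1,\dots,\lfloor\sqrt N\rfloor$, where trial $r$ uses the next $2J_r$ pieces of each walk and $J_r=N^{2r}J_0$. At most $4nJ_r/N^2$ steps precede trial $r$. By Chebyshev's inequality, its starting condition fails with probability at most $8/N^2$. By the Markov property, all the trials fail with probability at most
$$(1-c_0)^{\lfloor\sqrt N\rfloor}+8N^{-3/2}.$$
This is summable, and the trials use $J_0e^{o(N)}$ pieces in total. ∎

By (14), Markov's inequality and Borel–Cantelli, almost surely $\mathbb P(\mathsf B_N\mid\mathcal F_Q)\le e^{-KN^{d-2}}$ for large $N$. Take $\varepsilon'$ small and $x$ as in Lemma 11. Each unfrozen walk hits $x$ and then marks it with probability at least $c(1+|x|)^{2-d}\pi_i$. Since $\alpha_*=(p-q)(d-2)/D$, we get
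$$\mathbb P(Z>t\mid\mathcal F_Q)\ge\exp\Big(-\Big(\alpha_*E_Q+\sum_{i\notin Q}\mathcal E(\phi_i)+C\varepsilon'+o(1)\Big)N^{d-2}\Big)-e^{-KN^{d-2}}.$$
Let $\varepsilon'\to0$, and let $\boldsymbol\phi$ run through a minimizing sequence. This completes the proof of Theorem 2.

## 8. The minimizer: proof of Theorem 3(a)

From now on we are in case (R). Put $j(s)=\Theta(s_1^2,\dots,s_p^2)$ for $s\in\mathbb R^p$. Then $j(s)\le\min(1,|s|^{2p})$. Since $2p>2^*$, we also have $|\nabla j(s)|\le C|s|^{2^*-1}$.

**Lemma 12.** Suppose $\phi_i^n\ge0$, $\limsup_n\sum_i\mathcal E(\phi^n_i)\le I$ and $\liminf_n\int j(\boldsymbol\phi^n)\ge1$. After translations, a subsequence of $\boldsymbol\phi^n$ converges in $(\dot H^1)^p$ to a minimizer.

*Proof.* By (7), $\int j(\boldsymbol\phi^n)\to1$. The set where $\max_i\phi_i^n\le\varepsilon$ contributes at most $C\varepsilon^{2p-2^*}$ to this integral. So, for small $\varepsilon$ and along a subsequence, $|\{\phi_i^n>\varepsilon\}|\ge c$ for some $i$.

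Lieb's lemma [15, Lemma 6] says that a bounded sequence in $H^1$ whose level sets at a fixed positive height have measure bounded below has, after translations, a nonzero weak subsequential limit. Apply it to $(\phi^n_i-\varepsilon/2)_+$. We may then assume that $\boldsymbol\phi^n\to\boldsymbol\phi\ne0$ weakly and almost everywhere.

Let $v=\int j(\boldsymbol\phi)\le1$. The gradient bound gives $|j(s+s')-j(s)|\le\varepsilon|s|^{2^*}+C_\varepsilon|s'|^{2^*}$ for every $\varepsilon>0$. The Brezis–Lieb lemma [4] therefore gives $\int j(\boldsymbol\phi^n-\boldsymbol\phi)\to1-v$. By weak convergence and (7),
$$I\ge\sum_i\mathcal E(\phi_i)+\limsup_n\sum_i\mathcal E(\phi_i^n-\phi_i)\ge\sum_i\mathcal E(\phi_i)+I(1-v)^\gamma\ge I\big(v^\gamma+(1-v)^\gamma\big).$$
Thus $v\in\{0,1\}$, and $v=0$ is excluded because $\boldsymbol\phi\ne0$. So $v=1$, the limit is a minimizer, and the convergence is strong. ∎

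**Reduction to an ODE.** Let $\boldsymbol\phi\ge0$ be a minimizer, and put $\psi^2=p^{-1}\sum_i\phi_i^2$. Then $p\mathcal E(\psi)\le I$. By strict concavity of $\log(1-e^{-x})$, we have $j(\psi,\dots,\psi)\ge j(\boldsymbol\phi)$, with strict inequality wherever the $\phi_i$ are not all equal. In view of (7), all the $\phi_i$ equal $\psi$.

By (7), $\psi$ minimizes $p\mathcal E(\phi)-I\big(\int(1-e^{-\kappa\phi^2})^p\big)^\gamma$ over $\dot H^1$. Hence
$$-\Delta\psi=f(\psi),\qquad f(s)=2(d-2)\kappa I\,s\,e^{-\kappa s^2}(1-e^{-\kappa s^2})^{p-1}.\tag{15}$$
The function $f$ is smooth and bounded, and it is the same for all minimizers. By elliptic regularity $\psi$ is smooth and tends to $0$ at infinity. It is positive because it is superharmonic.

By the Pólya–Szegő inequality, the symmetric decreasing rearrangement $\psi^*$ is also a minimizer. So it solves (15), and its radial derivative is strictly negative for $r>0$. The Brothers–Ziemer theorem [5] says that equality in the Pólya–Szegő inequality forces a function to be a translate of its rearrangement, provided the gradient of the rearrangement is almost everywhere nonzero on its support. Applied to the compactly supported functions $(\psi-\varepsilon)_+$, it shows that $\psi$ is a translate of $\psi^*$.

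The next lemma completes the proof of Theorem 3(a). Uniqueness results of this kind are known in the ODE literature, for example [11]. We give a direct proof for our $f$.

**Lemma 13.** Equation (15) has at most one positive radial solution in $\dot H^1$. For this solution, $r^{d-2}\psi(r)$ has a finite positive limit.

*Proof.* Let $F(s)=\int_0^sf$ and $x=\kappa s^2$. The functions
$$\sigma(s)=\frac{sf'(s)}{f(s)}=1-2x+\frac{2(p-1)x}{e^x-1},\qquad\tau(s)=\frac{sf(s)}{F(s)}=\frac{2px}{e^x-1}$$
are strictly decreasing, and $\tau\ge1+\sigma$. Also $\sigma_0:=\sigma(0+)=2p-1$ satisfies $(\sigma_0-1)(d-2)>4$.

A positive radial solution has $\psi'<0$ for $r>0$. Define
$$a=-\frac{r\psi'}\psi>0,\qquad z=-\frac{rf(\psi)}{\psi'}>0,\qquad w=a+z-(d-2).$$
With a dot denoting $r\,d/dr$, equation (15) gives
$$\dot\psi=-a\psi,\qquad\dot a=aw,\qquad\dot z=z(d-\sigma(\psi)a-z).$$
Taylor expansion at $r=0$ gives $a\to0$ and
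$$z=d-\tfrac d{d+2}\,\sigma(\psi(0))\,a+o(a).\tag{16}$$

*Step 1: $w>0$.* The Pohozaev function
$$\mathcal P=r^d(\psi'^2+2F(\psi))+(d-2)r^{d-1}\psi\psi'=r^{d-2}\psi^2a\Big(a+\frac{2z}{\tau(\psi)}-(d-2)\Big)$$
satisfies $\mathcal P'=r^{d-1}F(\psi)\big(2d-(d-2)\tau(\psi)\big)$. The last factor is strictly decreasing in $r$, so $\mathcal P$ is eventually monotone. Since $\psi\in\dot H^1$, the Hardy and Sobolev inequalities give $\int_1^\infty|\mathcal P|\,dr/r<\infty$. Thus $\mathcal P(0)=\mathcal P(\infty)=0$. It follows that $\mathcal P$ first increases and then decreases, so $\mathcal P>0$ on $(0,\infty)$.

Initially $w$ is close to $2$. At a first zero of $w$ we would have
$$0\ge\dot w=z\big(2-(\sigma-1)a\big).$$
This gives $\sigma>1$ and hence $\tau>2$. But then $\mathcal P>0$ implies $w>0$, a contradiction.

*Step 2: behaviour at infinity.* By Step 1, $a$ is strictly increasing. It stays at most $d-2$, since otherwise $\dot a\ge a(a-d+2)$ would make it blow up at a finite radius.

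Since $\psi$ is decreasing and in $L^{2^*}$, we have $\psi\le Cr^{-(d-2)/2}$. So for some $\varepsilon>0$,
$$az=r^2f(\psi)/\psi\le Cr^2\psi^{\sigma_0-1}=O(r^{-\varepsilon}).$$
Together with $w>0$, this gives $0\le d-2-a<z=O(r^{-\varepsilon})$. In particular $a\to d-2$. Integrating $\dot\psi=-a\psi$ shows that $r^{d-2}\psi$ has a finite positive limit.

The functions $az\psi=r^2f(\psi)$ and $(d-2-a)\psi$ both tend to $0$. Their dotted derivatives are $(2-\sigma a)r^2f(\psi)$ and $-r^2f(\psi)$. By l'Hôpital's rule,
$$\frac{az}{d-2-a}\longrightarrow\sigma_0(d-2)-2>0.\tag{17}$$

*Step 3: comparison.* A radial solution is determined by its value at $0$. Suppose two solutions satisfy $\psi_1(0)>\psi_2(0)$. Parametrize each by $a\in(0,d-2)$, so that
$$\frac{d\log\psi}{da}=-\frac1w,\qquad\frac{d\log z}{da}=\Psi(a,z,\sigma(\psi)),\qquad\Psi(a,z,\sigma)=\frac{d-\sigma a-z}{a(a+z-d+2)}.$$

By (16), $\psi_1>\psi_2$ and $z_1>z_2$ for small $a$. While $z_1>z_2$, the ratio $\psi_1/\psi_2$ increases. At a first point where $z_1=z_2$, we would therefore have $\sigma(\psi_1)<\sigma(\psi_2)$ and so $dz_1/da>dz_2/da$, which is impossible. Both inequalities thus hold on all of $(0,d-2)$.

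Where $w>0$, the function $\Psi$ is decreasing in $\sigma$, and
$$\partial_z\Psi=\frac{(\sigma-1)a-2}{aw^2}.$$
This is positive when $a$ is near $d-2$ and $\sigma$ is near $\sigma_0$. Hence the ratio $z_1/z_2>1$ is increasing for $a$ near $d-2$. But by (17) it tends to $1$, a contradiction. ∎

## 9. Proofs of Theorem 3(b) and Corollary 4

**Proposition 14.** Fix finitely many tests and $\varepsilon>0$. Call a site $X$ a *centre* if, with $X$ in place of $X_t$, the two sides of (1) differ by at most $\varepsilon$ for each of these tests. There is $c>0$ such that, for large $t$,
$$\mathbb P(Z>t,\text{ there is no centre})\le e^{-(I+c)t^\gamma}.$$

*Proof.* Choose an integer $L$ such that $B(0,L)$ contains the supports of all the functions $\chi$, and $\int_{|y|>L}j(\psi,\dots,\psi)<1/4$. Let $M=2L+3$ and $K=I+1$, and let $\varepsilon'>0$ be small.

Convergence in $\dot H^1$ implies convergence of $j(\boldsymbol\phi)$ in $L^1(\mathbb R^d)$, and of $\phi_i^2$ in $L^1_{\rm loc}$. So Lemma 12 and Theorem 3(a) give $\delta\in(0,\varepsilon')$ with the following property. If $\sum_i\mathcal E(\phi_i)\le I+\delta$ and $\int j(\boldsymbol\phi)\ge1-3\delta$, then for some $y\in\mathbb R^d$,
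$$\max_i\|\phi_i^2-\psi^2(\cdot-y)\|_{L^1(B(y,L+1))}\le\varepsilon',\qquad\int_{B(y,L)^c}j(\boldsymbol\phi)<\tfrac12.\tag{18}$$

Apply Lemma 8 with these $K,M,\delta$. Take $m$ so large that, except with probability $O(e^{-KN^{d-2}})$, the following also holds for each test and every $|X|\le e^{2KN^{d-2}}$: replacing $F(\boldsymbol\ell(x+\cdot))$ by $\Theta_F(\bar{\boldsymbol\ell}(x))$ changes the left side of (1) by at most $\varepsilon'$. This is possible by Proposition 6 and a union bound.

By Lemma 9 with $\alpha=1$, except with probability $e^{-(I+\delta+o(1))N^{d-2}}$, every $\mathbf z\in\mathcal Z_k$ visited by all the walks has $\sum_ie^i(\mathbf z)<I+\delta$.

Outside these exceptional events, $Z>t$ yields $\mathbf z$, $\boldsymbol\phi$ and $y$ satisfying (13) and (18). The last inequalities in (13) and (18) force $\mathbf z+[0,1)^d$ to meet $B(y,L)$. Hence $B(y,L+1)\subset D_{\mathbf z}$, and
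$$\|u^i-\psi^2(\cdot-y)\|_{L^1(B(y,L+1))}\le2\varepsilon'\qquad\text{for all }i.$$
Each $\Theta_F$ is Lipschitz and each $\chi$ is uniformly continuous. So for $X=\lfloor Ny\rfloor$ the two sides of (1) differ by at most $C\varepsilon'+o(1)$, where $C$ depends only on the tests. For small $\varepsilon'$, this $X$ is a centre. ∎

*Proof of Theorem 3(b).* By Proposition 14 and Theorem 1, a centre exists with conditional probability tending to $1$. A diagonal argument gives sites $X_t$ for which (1) holds for any prescribed countable family of tests. Take for $\chi$ a countable family that is uniformly dense among the continuous functions supported in each ball of integer radius. Take for $F$ the functions $n_i(0)$ and the indicators of finite patterns.

General $\chi$ follow by approximation. General bounded local $F$ follow by the truncation in Step 3 of Proposition 6, whose error is controlled by (1) for the functions $n_i(0)$. ∎

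*Proof of Corollary 4(a).* Theorem 1, applied at $(1+\varepsilon)t$, shows that $Z/t\to1$ in conditional probability. Apply (1) with $F=F_Z$ and with $\chi$ approximating $1_{B(0,L)}$ from above and below. Then use $\int(1-e^{-\kappa\psi^2})^p=1$ and $\psi(y)\sim c|y|^{2-d}$. ∎

*Proof of Corollary 4(b).* The asymptotics of $\psi$ show that $b_*<\infty$ exactly when $d\ge5$.

Let $b>b_*$. In Section 7, take all the $\phi_i$ equal to a slightly dilated $C_c^\infty$ approximation of $\psi$ in $H^1$, and choose $T<b$. Ask all the walks to mark $0$ at time $0$. After time $n\le bt$, each walk spends expected time $O(N^2)$ in $N[-M,M)^d$. So with conditional probability $1-o(1)$, each spends at most $N^{5/2}=o(N^d)$ further steps there. By (14),
$$\mathbb P(Z_b>t)\ge\tfrac12\prod_i\pi_i-\mathbb P(\mathsf B_N).$$
This gives the lower bound $-I$. The upper bound follows from $Z_b\le Z$.

Let $b<b_*$. Choose $\varepsilon<1/4$ and $0\le\chi\le1$, supported in some $B(0,L)$, with
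$$\int\chi\psi^2>b+2\varepsilon,\qquad\int\chi\,(1-e^{-\kappa\psi^2})^p>\tfrac34 .$$
Apply Proposition 14 to the tests $(\chi,n_1(0))$ and $(\chi,F_Z)$. It remains to bound the probability that $Z_b>t$ and a centre $X$ exists. In that case the ball $B=B(X,Lt^{1/d})$ contains more than $t/2$ points of $\bigcap_i\mathcal R^i$, and $\ell^1(B)>(b+\varepsilon)t$.

If $|X|>t^2$, none of these points is counted in $Z_b$, so $Z>3t/2$. By Theorem 1 this has rate $(3/2)^\gamma I>I$.

If $|X|\le t^2$, then after time $bt$ the walk $S^1$ spends at least $\varepsilon t-1$ steps in one of polynomially many balls of volume $O(t)$. By the Markov property and (2), this case has probability at most $\mathbb P(Z_b>t)\,e^{-ct^\gamma}\le e^{-(I+c+o(1))t^\gamma}$. ∎

## References

1. A. Asselah, B. Schapira, *Large deviations for intersections of random walks*, Comm. Pure Appl. Math. 76 (2023); arXiv:2005.02735.
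2. A. Asselah, B. Schapira, *On the intersection of critical percolation clusters and other tree-like random graphs*, arXiv:2411.19145.
3. M. van den Berg, E. Bolthausen, F. den Hollander, *On the volume of the intersection of two Wiener sausages*, Ann. of Math. 159 (2004).
4. H. Brezis, E. Lieb, *A relation between pointwise convergence of functions and convergence of functionals*, Proc. Amer. Math. Soc. 88 (1983).
5. J. Brothers, W. Ziemer, *Minimal rearrangements of Sobolev functions*, J. Reine Angew. Math. 384 (1988).
6. F. Castell, *Large deviations for intersection local times in critical dimension*, Ann. Probab. 38 (2010).
7. A. Chiarini, M. Nitzschner, *Lower bounds for bulk deviations for the simple random walk on $\mathbb Z^d$, $d\ge3$*, arXiv:2312.17074.
8. T. Delmotte, *Parabolic Harnack inequality and estimates of Markov chains on graphs*, Rev. Mat. Iberoam. 15 (1999).
9. M. Donsker, S. R. S. Varadhan, *Asymptotic evaluation of certain Markov process expectations for large time, I and III*, Comm. Pure Appl. Math. 28 (1975) and 29 (1976).
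10. N. Eisenbaum, *Une version sans conditionnement du théorème d'isomorphisme de Dynkin*, Séminaire de Probabilités XXIX (1995).
11. L. Erbe, M. Tang, *Structure of positive radial solutions of semilinear elliptic equations*, J. Differential Equations 133 (1997).
12. D. Erhard, J. Poisat, *Uniqueness and tube property for the Swiss cheese large deviations*, arXiv:2309.02822.
13. K. Khanin, A. Mazel, S. Shlosman, Ya. Sinai, *Loop condensation effects in the behavior of random walks*, The Dynkin Festschrift (1994).
14. X. Li, A.-S. Sznitman, *Large deviations for occupation time profiles of random interlacements*, Probab. Theory Related Fields 161 (2015).
15. E. Lieb, *On the lowest eigenvalue of the Laplacian for the intersection of two domains*, Invent. Math. 74 (1983).
16. J. Park, *Asymptotics of Brownian occupation measures with unusually large intersections*, arXiv:2604.08127.
17. P. Phetpradap, *Intersections of random walks*, PhD thesis, University of Bath (2011).
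18. A.-S. Sznitman, *An isomorphism theorem for random interlacements*, Electron. Commun. Probab. 17 (2012).
19. A.-S. Sznitman, *On bulk deviations for the local behavior of random interlacements*, arXiv:1906.05809.
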